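\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Green's conjecture in bounded codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $c$ and all sufficiently large $g$, Green's conjecture on the syzygies of canonical curves is proved outside a subvariety of codimension greater than $c$ in the moduli space of curves of genus $g$. The proof rests on a second-order local study of the pencils which violate Petri's condition.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$ with canonical bundle $K$, and let $K_{p,2}(C,K)$ be the middle cohomology of the Koszul complex
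\begin{equation*}
\textstyle\bigwedge^{p+1}H^0(K)\otimes H^0(K)\rightarrow \bigwedge^{p}H^0(K)\otimes H^0(2K)\rightarrow \bigwedge^{p-1}H^0(K)\otimes H^0(3K).
\end{equation*}
Green's conjecture \cite{G} asserts that
\begin{equation*}
K_{p,2}(C,K)=0\quad\text{for all } p<\Cliff(C),
\end{equation*}
where $\Cliff(C)$ is the Clifford index. By the appendix of Green and Lazarsfeld to \cite{G}, the group is not zero for $p=\Cliff(C)$.

The conjecture was proved at the general curve by Voisin \cite{V1}, \cite{V2} (see also \cite{AFPRW} and \cite{K}). Together with work of Teixidor \cite{T}, Hirschowitz--Ramanan \cite{HR} and Aprodu \cite{A}, her theorems give it for the general curve of each gonality and for every curve of odd genus and maximal gonality. It is also known on some small loci, notably for all smooth curves on $K3$ surfaces \cite{AF}. How large the set of exceptions could be has remained open. To our knowledge, no lower bound for its codimension in the moduli space $\mathcal{M}_g$ which grows with $g$ has been available.

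We prove such a bound (Theorem \ref{green}). \emph{If $c\geq 1$ and}
\begin{equation}
g\geq (200c)^{50c^{2}},  \label{g}
\end{equation}
\emph{then Green's conjecture holds for all curves outside a closed subvariety of codimension greater than $c$ in $\mathcal{M}_g$.} Thus it holds at the general point of every subvariety of codimension at most $c$, however that subvariety is defined. For large $g$ one may take $c=\lfloor(\log g)^{1/3}\rfloor$. We do not prove the conjecture for every curve.

The link with deformation theory is a criterion of Aprodu, recalled in \S\ref{syz}, which deduces the conjecture from a bound on the dimensions of the varieties $W^1_d(C)$. Throughout, a \emph{pencil} means a basepoint-free pencil, possibly incomplete, that is, a nonconstant map
\begin{equation*}
f:C\rightarrow \mathbb{P}^1
\end{equation*}
taken up to automorphisms of $\mathbb{P}^1$. Put $A=f^{*}\mathcal{O}(1)$. The kernel of the Petri map of the pencil is $H^0(K-2A)$, and we call the pencil \emph{special} if this space is not zero. The general curve has no special pencils; a local proof is due to Arbarello and Cornalba \cite{AC}, \cite{AC2}. However, special pencils appear already along divisors of $\mathcal{M}_g$. What we show is that, in the relevant degrees, it takes more than $c$ conditions for a curve to have infinitely many of them (Theorem \ref{finite}).

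The idea is as follows. Let $C$ be very general in a subvariety $Z$ of codimension at most $c$, and let $\Lambda\subseteq H^0(2K)$ be the conormal space of $Z$ at $C$. A special pencil of degree near $g/2$ gives an element
\begin{equation*}
q=\omega\cdot df\in\Lambda,\qquad 0\neq\omega\in H^0(K-2A).
\end{equation*}
About three quarters of the zeros of $q$ make up the ramification divisor $R$ of $f$. By differentiating the equations of $Z$ along Schiffer variations at two points we obtain a kernel $Q_q(x,y)$ which depends linearly on $q$. This kernel has small rank on the points of $R$, and larger rank between $R$ and the other zeros of $q$. So it singles out $R$ among the zeros of $q$, by equations whose degree in $q$ is independent of $g$. It follows that, except for a small proportion of its points, $R$ belongs to a family of divisors parametrized by a subvariety of $\mathbb{P}(\Lambda)$ of bounded degree. Such a variety has no nonconstant rational map to the Jacobian of $C$. Hence, if there were infinitely many special pencils, two of them would have ramification divisors which are nearly linearly equivalent. A first-order computation shows that this imposes more than $c$ conditions on $C$.

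Some restriction on $c$ is needed for the finiteness statement. For example, let $C$ be a double cover of an elliptic curve $E$. Then $K$ is pulled back from a line bundle of degree $g-1$ on $E$, so each pencil of degree less than $(g-1)/2$ on $E$ gives a special pencil on $C$. These curves have codimension $g-1$. We do not expect (\ref{g}) to be near the true threshold.

The dimension counts with normal sheaves that we use are those of \cite{AC}. Evaluating a second fundamental form on pairs of Schiffer variations is a method of Colombo--Pirola--Tortora \cite{CPT} and Colombo--Frediani--Ghigi \cite{CFG}, who applied it to the period map. The passage from equations of high degree and high multiplicity to equations of low degree (Lemma \ref{low}) follows the method of Bombieri, Skoda and Esnault--Viehweg; see \cite{EV} and \cite{L}.

We write tensor products of line bundles additively, and we identify a reduced divisor with its set of points.

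\section{Deformations of curves and Schiffer variations}

\subsection{Curves with many moduli}

Fix integers $c\geq1$ and $g$ satisfying (\ref{g}), and an integer $d$ with
\begin{equation}
\left| 2d-g-2\right| \leq c.  \label{d}
\end{equation}
Let $\mathcal{M}$ be the moduli space of curves of genus $g$ with a level three structure. It is smooth and carries a universal curve. Fix an irreducible subvariety
\begin{equation*}
Z\subseteq\mathcal{M},\qquad \dim Z\geq 3g-3-c.
\end{equation*}
From now on $C$ is a very general point of $Z$, and
\begin{equation*}
\Lambda\subseteq H^0(2K)=T^{*}_{C}\mathcal{M},\qquad\dim\Lambda\leq c,
\end{equation*}
is the conormal space of $Z$ at $C$.

The data on curves that we shall consider (maps, finite sets of points, linear equivalences) are parametrized by countably many varieties over $\mathcal{M}$. So, if the very general curve of $Z$ carries data of a given kind, there is a family of curves with such data over a smooth irreducible base which dominates $Z$. At a general point of that base the image of the Kodaira--Spencer map is the tangent space of $Z$. We refer to this as \emph{spreading out} the data.

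We need the following result of Arbarello and Cornalba \cite[Corollary 6.11]{AC}. Suppose that an irreducible family of maps from smooth curves to a fixed smooth surface is given, each map being birational onto its image. Then at a general member the characteristic map has image meeting the torsion sections of the normal sheaf only in zero. In particular the curves have at most $h^0(N')$ moduli, where $N'$ is the normal sheaf modulo torsion.

\begin{lemma}
\label{many}
i) The gonality of $C$ is at least $(g+2-c)/2$.

ii) The Jacobian of $C$ is simple.

iii) If $f:C\rightarrow\mathbb{P}^1$ has degree $d$, no field lies strictly between $\mathbb{C}(f)$ and $\mathbb{C}(C)$.

iv) Write the ramification divisor of such a map as $R=R_1+R_2$, where $R_1$ is the sum of the points of ramification index exactly two. Then
\begin{equation*}
\deg R_1\geq 3g-3c,\qquad \deg R_2\leq 4c.
\end{equation*}

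v) Let $\varphi:C\rightarrow F$ be a map to a Hirzebruch surface which is birational onto its image. The number of points at which $d\varphi$ vanishes is at most
\begin{equation*}
-\deg\varphi^{*}K_F-2g+2+c.
\end{equation*}
\end{lemma}

\begin{proof}
i) Curves of gonality $k$ have at most $2g+2k-5$ moduli.

ii) A family of curves whose general Jacobian has endomorphism ring larger than $\mathbb{Z}$ has at most $2g-2$ moduli \cite{CGT}.

iii) By ii) an intermediate curve would be rational. Then $C$ would have gonality at most $d/2$, against i).

iv) Covers of $\mathbb{P}^1$ with $\nu$ ramification points have at most $\nu-3$ moduli, so $f$ has $\nu\geq 3g-c$ ramification points. Also
\begin{equation*}
\deg R_1+2(\nu-\deg R_1)\leq\deg R=2g-2+2d\leq 3g+c.
\end{equation*}
Both inequalities follow.

v) Suppose that $d\varphi$ vanishes at $\kappa$ points, and spread out. At a general member
\begin{equation*}
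\deg N'\leq 2g-2-\deg\varphi^{*}K_F-\kappa,
\end{equation*}
and
\begin{equation*}
3g-3-c\leq h^0(N')\leq\max\{g,\ \deg N'+1-g\}.
\end{equation*}
Since $g<3g-3-c$, the assertion follows.
\end{proof}

\begin{lemma}
\label{conormal}
Let $\mathcal{C}\rightarrow B$ be a family of smooth curves over a smooth base, with fiber $C$ at $b$. If $q\in H^0(2K)$ lifts to a section of $\Omega^1_{\mathcal{C}}|_C\otimes K$, then $q$ annihilates the image of the Kodaira--Spencer map $T_bB\rightarrow H^1(T_C)$.
\end{lemma}

\begin{proof}
The transpose of the Kodaira--Spencer map is the coboundary
\begin{equation*}
H^0(2K)\rightarrow T_b^{*}B\otimes H^1(K)
\end{equation*}
of the sequence $0\rightarrow T_b^{*}B\otimes K\rightarrow\Omega^1_{\mathcal{C}}|_C\otimes K\rightarrow 2K\rightarrow0$.
\end{proof}

\subsection{Schiffer variations to second order}\label{schiffer}

Let $x_1,\ldots,x_l$ be distinct points of $C$, with local coordinates $z_i$ centered on them. For small $s=(s_1,\ldots,s_l)$, remove a small disk about each $x_i$ and glue in a disk with coordinate $\zeta_i$ by the rule
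\begin{equation}
\zeta_i=z_i\sqrt{1-2s_i/z_i^2},\qquad\text{so that}\qquad z_i^2=\zeta_i^2+2s_i.  \label{glue}
\end{equation}
Call the resulting curve $C(s)$. The Kodaira--Spencer class of $\partial/\partial s_i$ at $s=0$ is given by the polar part $z_i^{-1}\partial/\partial z_i$. We normalize Serre duality so that its pairing with a quadratic differential $h(z_i)\,dz_i^2$ is $h(0)$. Notice that repeating the construction on $C(s)$, with coordinates $\zeta_i$ and parameters $s'$, gives $C(s+s')$.

Let $u$ be a holomorphic function on $\mathcal{M}$ near $C$. Its differential at $C(s)$ is a holomorphic quadratic differential $q(s)$ on $C(s)$. On the $i$-th disk write
\begin{equation*}
q(s)=h_i(\zeta_i,s)\,d\zeta_i^2 .
\end{equation*}
By the remark just made,
\begin{equation}
\frac{\partial}{\partial s_i}\,u(C(s))=h_i(0,s).  \label{first}
\end{equation}
For $v\in\mathbb{C}^l$ put $\partial_v=\sum v_i\,\partial/\partial s_i$. Outside the disks the curves $C(s)$ are identified with $C$, so there we can form
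\begin{equation*}
\dot q_v=\partial_v\,q(s)|_{s=0}.
\end{equation*}
Near $x_i$ we have $q(s)=h_i(\zeta_i,s)\,z_i^2(z_i^2-2s_i)^{-1}dz_i^2$. Hence $\dot q_v$ extends meromorphically to $C$, and with $z=z_i$ and $h(z)=h_i(z,0)$ it is given near $x_i$ by
\begin{equation}
\dot q_v=\left( (\partial_vh_i)(z,0)+v_i\left( \frac{2h(z)}{z^2}-\frac{h'(z)}{z}\right) \right) dz^2.  \label{second}
\end{equation}

Now choose local equations of $Z$ at $C$ whose differentials are a basis of $\Lambda$. For $q\in\Lambda$ let $u_q$ be the linear combination of these equations whose differential at $C$ is $q$. For two distinct points $x_1=x$ and $x_2=y$ define
\begin{equation*}
Q_q(x,y)=\left. \frac{\partial^2}{\partial s_1\partial s_2}\,u_q(C(s))\right|_{s=0}.
\end{equation*}

\begin{lemma}
\label{kernel}
$Q_q$ is a meromorphic section of $2K\boxtimes 2K$ on $C\times C$, with at most a double pole along the diagonal and no other pole. It depends linearly on $q\in\Lambda$. In the notation above, with $u=u_q$,
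\begin{equation}
\dot q_v(y)=\sum\nolimits_i v_i\,Q_q(x_i,y)\qquad\text{for } y\notin\{x_1,\ldots,x_l\}.  \label{third}
\end{equation}
\end{lemma}

\begin{proof}
Linearity is clear. Formula (\ref{third}) follows by adding $y$ to the points $x_i$ and differentiating (\ref{first}) for the point $y$. Taking $l=1$ and using (\ref{second}), we see that $Q_q(x,\cdot)$ is a quadratic differential with at most a double pole at $x$ and no other pole. Since $Q_q$ is symmetric, the same is true in the other variable. By Hartogs' theorem $Q_q$ is a holomorphic section of $2K\boxtimes2K$ off the diagonal. Its Laurent expansion along the diagonal has no terms of order below $-2$, since this is so for each fixed $x$.
\end{proof}

\section{Deformations of pencils and their ramification divisors}

\subsection{The kernel attached to a special pencil}\label{attached}

Let $\mathcal{H}\rightarrow\mathcal{M}$ be the space of curves with a map of degree $d$ to $\mathbb{P}^1$. It is smooth of dimension $2g-2+2d$, since the normal sheaf of such a map is a torsion sheaf of that length. The special maps from curves of $Z$ form a closed subset of $\mathcal{H}$. Stratify it by finitely many smooth $PGL_2$-invariant subvarieties. By generic smoothness, each special map $f$ from our curve $C$ lies on a stratum $\mathcal{H}_0$ which is submersive over $Z$ at $f$. So $\dim\mathcal{H}_0\geq\dim Z+3$, and by (\ref{d})
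\begin{equation}
\operatorname{codim}(\mathcal{H}_0,\mathcal{H})\leq 2c.  \label{codim}
\end{equation}

Fix such an $f$. Since $f^{*}T_{\mathbb{P}^1}=2A$, we may choose a nonzero section $\omega$ of $K\otimes f^{*}K_{\mathbb{P}^1}$ and put
\begin{equation*}
q=\omega\cdot df\in H^0(2K),\qquad \operatorname{div}(q)=R+\operatorname{div}(\omega).
\end{equation*}
The differential of the universal map over $\mathcal{H}$ provides a lifting of $q$ as in Lemma \ref{conormal}. So $q$ annihilates the image of $T_f\mathcal{H}$. This image contains the tangent space of $Z$, so $q\in\Lambda$.

Let $P$ be the set of points of $R_1$ at which $\omega$ does not vanish. These are simple zeros of $q$. Let $P'$ be the set of zeros of $\omega$ at which $f$ is unramified. Finally put
\begin{equation*}
n=4c+1,\qquad m=40c.
\end{equation*}

\begin{proposition}
\label{detect}
i) If $x_1,\ldots,x_n,y_1,\ldots,y_n$ are distinct points of $R_1$, then
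\begin{equation*}
\det\left( Q_q(x_i,y_j)\right) =0.
\end{equation*}

ii) Let $S\subseteq P$ and $S'\subseteq P'$ each have at least $m$ elements. Then there are at least
\begin{equation*}
\left( |S|\,|S'|/m^2\right)^{n}
\end{equation*}
choices of subsets $\{x_1,\ldots,x_n\}\subseteq S$ and $\{y_1,\ldots,y_n\}\subseteq S'$ for which this determinant is not zero.
\end{proposition}

\begin{proof}
i) At each $r\in R_1$ choose a coordinate $w_r$ on $\mathbb{P}^1$ centered on $f(r)$ and a coordinate $z_r$ on $C$ with $w_r\circ f=z_r^2$. Form the curves $C(s)$ of \S\ref{schiffer}, using all the points of $R_1$. By (\ref{glue}), $f$ extends to $C(s)$ by $w_r=\zeta_r^2+2s_r$. So $s\mapsto C(s)$ lifts to a map into $\mathcal{H}$.

The pull-back of $u_q$ to $\mathcal{H}$ has a critical point at $f$, because $q$ annihilates the image of $T_f\mathcal{H}$. It also vanishes on $\mathcal{H}_0$. By (\ref{codim}) its Hessian has an isotropic subspace of codimension at most $2c$, and so has rank at most $4c$. Therefore the matrix
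\begin{equation*}
\mathsf{H}=\left( \left. \frac{\partial^2u_q(C(s))}{\partial s_r\,\partial s_{r'}}\right|_{s=0}\right)_{r,r'\in R_1}
\end{equation*}
has rank at most $4c$. Its off-diagonal entries are the $Q_q(r,r')$, and this proves i).

ii) Let $S_0\subseteq P$ have $m$ elements and let $S_0'\subseteq P'$ have $13c+1$ elements. We claim that
\begin{equation}
\rank\left( Q_q(x,y)\right)_{x\in S_0,\,y\in S_0'}>4c.  \label{claim}
\end{equation}
Suppose not. Regard $\mathbb{C}^{S_0}$ as a subspace of $\mathbb{C}^{R_1}$, and let
\begin{equation*}
V=\left\{ v\in\mathbb{C}^{S_0}:\ \mathsf{H}v=0,\ \ \dot q_v\text{ vanishes on }S_0'\right\} .
\end{equation*}
By (\ref{third}), $V$ has codimension at most $8c$ in $\mathbb{C}^{S_0}$.

At $r\in R_1$ write $q=h(z)\,dz^2$ with $z=z_r$ and $h=a_rz+b_rz^2+\cdots$. Then
\begin{equation*}
\frac{2h}{z^2}-\frac{h'}{z}=\frac{a_r}{z}+O(z).
\end{equation*}
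For $v\in V$ we have $(\partial_vh_r)(0,0)=(\mathsf{H}v)_r=0$ by (\ref{first}). So (\ref{second}) becomes
\begin{equation*}
\dot q_v=\left( \frac{a_rv_r}{z}+O(z)\right) dz^2\qquad\text{at every }r\in R_1.
\end{equation*}

Now let
\begin{equation*}
\sigma\in H^0\left( f^{*}T_{\mathbb{P}^1}+S_0'-R_2\right) ,
\end{equation*}
and write $\sigma=\sigma_r(z)\,\partial/\partial w_r$ near $r$. The vector field $\sigma/df$ has at most simple poles, on $R_1\cup S_0'$, and near $r$ it equals $(\sigma_r(z)/2z)\,\partial/\partial z$. The residue theorem for the one-form $\dot q_v\cdot\sigma/df$ gives
\begin{equation*}
\sum\nolimits_{r\in S_0}v_r\,a_r\,\sigma_r'(0)=0\qquad\text{for all }v\in V.
\end{equation*}
Since $a_r\neq0$ for $r\in S_0$, the map $\sigma\mapsto(\sigma_r'(0))_{r\in S_0}$ has rank at most $8c$. By Riemann--Roch, its domain has dimension at least
\begin{equation*}
2d+(13c+1)-4c+1-g\geq 8c+4.
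\end{equation*}
So its kernel has dimension at least four.

A meromorphic vector field on $\mathbb{P}^1$ with a pole pulls back to a section whose polar divisor has degree at least $d>13c+1$. So the sections $\sigma$ which are pulled back from $\mathbb{P}^1$ form a space of dimension at most three. Choose $\sigma$ in the kernel which is not pulled back. It defines a map $\varphi$ from $C$ to the Hirzebruch surface $F$ which completes the total space of $T_{\mathbb{P}^1}$. By Lemma \ref{many}iii), $\varphi$ is birational onto its image, and by construction $d\varphi$ vanishes on $S_0$. The class $-K_F$ is twice the section at infinity plus four fibers. Lemma \ref{many}v) now gives
\begin{equation*}
40c\leq 4d+2(13c+1)-2g+2+c\leq 29c+8,
\end{equation*}
which is false. This proves (\ref{claim}).

Thus each pair of $m$-element subsets of $S$ and $S'$ contains a pair of $n$-element subsets with nonzero determinant. By double counting, the number of the latter pairs is at least
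\begin{equation*}
\binom{|S|}{n}\binom{|S'|}{n}\binom{m}{n}^{-2}\geq\left( |S|\,|S'|/m^2\right)^n. \qedhere
\end{equation*}
\end{proof}

\subsection{The difference of two pencils}

The next proposition applies to all pencils of degree $d$, special or not.

\begin{proposition}
\label{apart}
Let $f$ and $f'$ be distinct pencils of degree $d$ on $C$, with line bundles $A$ and $A'$. Then $2A-2A'$ is not linearly equivalent to a divisor supported on at most $g/5$ points.
\end{proposition}

\begin{proof}
Suppose that it is equivalent to a divisor supported on a set $D$ of $e\leq g/5$ points. Spread out the pencils, the points and the equivalence to a family $\mathcal{C}\rightarrow B$, and take $C$ to be a very general fiber. Locally on $B$ choose bases $s_0,s_1$ and $s_0',s_1'$ of the two pencils.

Let $U$ be the space of quadruples
\begin{equation*}
(\tau_0,\tau_1,\tau_0',\tau_1')\in H^0(K-A)^{\oplus2}\oplus H^0(K-A')^{\oplus2}
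\end{equation*}
such that
\begin{equation*}
\eta:=s_0\tau_0+s_1\tau_1=s_0'\tau_0'+s_1'\tau_1'\in H^0(K-D).
\end{equation*}
Then
\begin{equation*}
\dim U\geq 4(g-d+1)-g-e\geq g-2c-e.
\end{equation*}

Choose local frames $\epsilon,\epsilon'$ of the two line bundles on $\mathcal{C}$. Under the given equivalence, $\phi=\epsilon^2/\epsilon'^2$ is a meromorphic function whose divisor is supported on the sections through $D$. Using the frames to regard the $s_i,s_i'$ as functions and the $\tau_i,\tau_i'$ as sections of $K$, put
\begin{equation*}
\theta=\sum\nolimits_i\tau_i\,ds_i-\sum\nolimits_i\tau_i'\,ds_i'+\frac{\eta}{2}\,\frac{d\phi}{\phi},
\end{equation*}
the differentials being taken on $\mathcal{C}$. Replacing $\epsilon$ by $\rho\epsilon$ adds $-\eta\,d\rho/\rho$ to the first sum and $\eta\,d\rho/\rho$ to the last term, and similarly for $\epsilon'$. So $\theta$ is independent of the frames. It has no poles, since $\eta$ vanishes on $D$. By Lemma \ref{conormal} its image in $H^0(2K)$ lies in $\Lambda$. Hence the subspace $U_0\subseteq U$ on which this image is zero satisfies
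\begin{equation}
\dim U_0\geq g-3c-e>g-d/2.  \label{U0}
\end{equation}

Away from $D$ we can choose the frames so that $\phi=1$. Writing a dot for the derivative in a local coordinate on $C$, we then have, for each element of $U_0$,
\begin{equation}
\begin{pmatrix} s_0&s_1\\ \dot s_0&\dot s_1\end{pmatrix}
\begin{pmatrix}\tau_0\\ \tau_1\end{pmatrix}
=
\begin{pmatrix} s_0'&s_1'\\ \dot s_0'&\dot s_1'\end{pmatrix}
\begin{pmatrix}\tau_0'\\ \tau_1'\end{pmatrix}.  \label{wronski}
\end{equation}
The determinants $W$ and $W'$ of the two square matrices are the Wronskians of the pencils. As $W\neq0$, an element of $U_0$ is determined by $(\tau_0',\tau_1')$. For two elements $\tau,\tilde\tau$ of $U_0$ put
\begin{equation*}
\Delta=\tau_0\tilde\tau_1-\tau_1\tilde\tau_0,\qquad
\Delta'=\tau_0'\tilde\tau_1'-\tau_1'\tilde\tau_0'\in H^0(2K-2A').
\end{equation*}
By (\ref{wronski}), $W\Delta=W'\Delta'$ away from $D$. So $\Delta'$ vanishes at each point outside $D$ at which $f$ ramifies and $f'$ does not.

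By Lemma \ref{many}iii), the map $(f,f'):C\rightarrow\mathbb{P}^1\times\mathbb{P}^1$ is birational onto its image. By Lemma \ref{many}v), the two pencils therefore have at most $4d-2g+2+c\leq3c+6$ common ramification points. Using Lemma \ref{many}iv), we conclude that all the $\Delta'$ are sections of one line bundle, of degree at most
\begin{equation*}
(4g-4-2d)-(3g-3c)+e+(3c+6)\leq e+7c.
\end{equation*}
This is less than the gonality of $C$. So the $\Delta'$ span a space of dimension at most one.

If some $\Delta'$ is not zero, Cramer's rule expresses every pair $(\tau_0',\tau_1')$ coming from $U_0$ as a combination of two fixed ones with constant coefficients, so $\dim U_0\leq2$. If all the $\Delta'$ are zero, these pairs are proportional over $\mathbb{C}(C)$. Then one of their two entries determines them, and by Clifford's theorem
\begin{equation*}
\dim U_0\leq h^0(K-A')\leq g-d/2.
\end{equation*}
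Both conclusions contradict (\ref{U0}).
\end{proof}

\subsection{Equations of bounded degree}\label{equations}

The conditions in Proposition \ref{detect} concern the zeros of $q$, and eliminating the zeros leads to equations in $q$ whose degree grows with $g$. The next lemma removes this growth at the cost of a small error.

\begin{lemma}
\label{low}
Consider a matrix with $\nu$ rows, each of whose columns consists of forms on $\mathbb{P}^a$ of one degree, at most $b$. Let $\lambda(p)$ be $\nu$ minus its rank at $p$. Let $\ell$ and $t$ be integers with $0\leq\ell\leq\nu$ and $t\geq1$. Then there is a closed set $V$, defined by forms of degree at most $ab\nu/t$, such that
\begin{equation*}
\{\lambda\geq\ell\}\subseteq V\subseteq\{\lambda>\ell-t\}.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume $a\geq1$. Let $\mathfrak{a}$ be the ideal sheaf generated by the minors of size $\nu-\ell+t$. Its zero set is $\{\lambda>\ell-t\}$. If $\mathfrak{a}=0$, take $V=\mathbb{P}^a$. Otherwise let $V$ be the zero set of the multiplier ideal
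\begin{equation*}
\mathcal{J}=\mathcal{J}(\mathfrak{a}^{a/t})
\end{equation*}
(see \cite[\S\S9.2--9.4]{L}). Then $V$ is contained in the zero set of $\mathfrak{a}$. At a point where $\lambda\geq\ell$ the minors vanish to order at least $t$. So $\mathfrak{a}^{a/t}$ has multiplicity at least $a$ there, and the point lies in $V$.

The sheaf $\mathfrak{a}(b\nu)$ is globally generated. By Nadel's vanishing theorem,
\begin{equation*}
H^i(\mathcal{J}(j))=0\qquad\text{for } i>0\text{ and } j+a+1>ab\nu/t.
\end{equation*}
So $\mathcal{J}(\lfloor ab\nu/t\rfloor)$ is $0$-regular, and therefore globally generated.
\end{proof}

We apply this to two functions on the space $\mathbb{P}(\Lambda)$ of lines in $\Lambda$. Choose $\alpha_1,\alpha_2\in H^0(K)$ and put
\begin{equation*}
\beta(x,y)=\alpha_1(x)\alpha_2(y)-\alpha_2(x)\alpha_1(y).
\end{equation*}
By Lemma \ref{kernel},
\begin{equation*}
D_q=\det\left( Q_q(x_i,y_j)\right)_{1\leq i,j\leq n}\cdot\prod\nolimits_{i,j}\beta(x_i,y_j)^2
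\end{equation*}
is an element of $H^0((2n+2)K)^{\otimes2n}$, and it is homogeneous of degree $n$ in $q$. For $q\neq0$ let $T_q\subseteq C^{2n}$ be the finite scheme
\begin{equation*}
q(x_1)=\cdots=q(x_n)=q(y_1)=\cdots=q(y_n)=D_q=0,
\end{equation*}
and let $\Sigma_q\subseteq C$ be the set of zeros of $q$, taken without multiplicities. Define
\begin{equation*}
\lambda(q)=\operatorname{length}T_q,\qquad \lambda'(q)=4g-4-|\Sigma_q|.
\end{equation*}

Both are of the form considered in Lemma \ref{low}. Indeed, for $j\geq4$ the restriction of $H^0(jK)$ to the scheme $\operatorname{div}(q)$ is surjective, with kernel $q\cdot H^0((j-2)K)$. So $\lambda(q)$ is the dimension of the quotient of $H^0((2n+6)K)^{\otimes 2n}$ by the multiples of $q$ in each of the $2n$ factors and by $D_q\cdot H^0(4K)^{\otimes2n}$. Here
\begin{equation*}
\nu=\left( (4n+11)(g-1)\right)^{2n},\qquad b=n.
\end{equation*}
Likewise $\lambda'(q)$ is the length of the scheme on which $q$ and its first derivative vanish. So it is the dimension of the quotient of $H^0(9K)$ by $q\cdot H^0(7K)$ and by the spaces $(\psi\,dq-q\,d\psi)\cdot H^0(4K)$ for $\psi\in H^0(2K)$. Here $\nu=17(g-1)$ and $b=1$.

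For $\lambda$ and $\lambda'$ respectively we take
\begin{equation*}
t=\left\lfloor \left( \varepsilon g^2/m^2\right)^n\right\rfloor ,\qquad t'=\lfloor\varepsilon g\rfloor,\qquad\text{where }\varepsilon=\frac1{100}.
\end{equation*}
Call the resulting closed sets $V_\ell$ and $V'_{\ell'}$. Since $a\leq c$, $n\leq5c$ and $4n+11\leq31c$, the equations of $V_\ell$ have degree at most
\begin{equation*}
c\cdot5c\cdot2\left( 100\cdot(31c)^2(40c)^2\right)^{5c}\leq(112c)^{22c}.
\end{equation*}
Those of $V'_{\ell'}$ have degree at most $3400c$, which is smaller. Let $\mathcal{Y}$ be the finite set of irreducible components of all the intersections $V_\ell\cap V'_{\ell'}$. By B\'ezout's theorem and (\ref{g}),
\begin{equation}
(\deg Y)^2\leq(112c)^{44c^2}<g\qquad\text{for all }Y\in\mathcal{Y}.  \label{degree}
\end{equation}

For each $Y\in\mathcal{Y}$ fix a smooth dense open subset $Y^{\circ}$ with the following two properties:

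\begin{enumerate}
\item the sets $\Sigma_q$, $q\in Y^{\circ}$, form a finite \'etale cover $\Sigma\rightarrow Y^{\circ}$;

\item the zero set of $D_q$ in the $2n$-fold fiber product of $\Sigma$ over $Y^{\circ}$ is a union of connected components.
\end{enumerate}

\begin{lemma}
\label{constant}
Each union of connected components of $\Sigma$ is a family of linearly equivalent divisors on $C$.
\end{lemma}

\begin{proof}
Such a union defines a morphism $Y^{\circ}\rightarrow\Pic(C)$. If $\dim Y>0$, two general points of $Y$ lie on an irreducible curve which is a linear section of $Y$. By (\ref{degree}) this curve has geometric genus less than $g$. Since the Jacobian of $C$ is simple of dimension $g$, the morphism is constant on the curve. So it is constant on $Y^{\circ}$.
\end{proof}

We denote by
\begin{equation*}
\Xi\subseteq\Pic(C)
\end{equation*}
the finite set of classes which arise in Lemma \ref{constant} as $Y$ runs over $\mathcal{Y}$.

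\subsection{Finiteness of special pencils}

\begin{proposition}
\label{near}
Let $f$ be a special pencil of degree $d$ on $C$ with ramification divisor $R$, and let $q=\omega\cdot df$ be as in \S\ref{attached}. Suppose that $\beta(x,y)\neq0$ for all distinct $x,y\in\Sigma_q$. Then for some $\xi\in\Xi$ the class $R-\xi$ contains a divisor supported on at most $g/10$ points.
\end{proposition}

\begin{proof}
Put $\ell=\lambda(q)$ and $\ell'=\lambda'(q)$, and let $Y$ be a component of $V_\ell\cap V'_{\ell'}$ which contains $q$. Choose a holomorphic map from a disk to $Y$ which sends the center to $q$ and all other points into $Y^{\circ}$. Let $q_*$ be the image of a point close to the center and different from it. Then
\begin{equation*}
\lambda(q)-\lambda(q_*)<t,\qquad\lambda'(q)-\lambda'(q_*)<t'.
\end{equation*}

Sending each zero of $q_*$ to the nearby zero of $q$ gives a surjection
\begin{equation*}
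\pi:\Sigma_{q_*}\rightarrow\Sigma_q,\qquad|\Sigma_{q_*}|-|\Sigma_q|<\varepsilon g.
\end{equation*}
Let $\Sigma^1\subseteq\Sigma_q$ consist of the points with only one preimage, and let $\Sigma^1_*=\pi^{-1}(\Sigma^1)$. Then
\begin{equation}
|\Sigma_q\setminus\Sigma^1|\leq\varepsilon g,\qquad|\Sigma_{q_*}\setminus\Sigma_*^1|\leq2\varepsilon g.  \label{single}
\end{equation}

The schemes $T$ form a finite analytic space over the disk. After shrinking the disk, it is a disjoint union of pieces, one for each point of $T_q$. On each piece the length of the fiber is upper semicontinuous. It follows that $\pi$, applied to each coordinate, maps the points of $T_{q_*}$ into $T_q$, and that
\begin{equation}
\text{fewer than $t$ points of $T_q$ lie outside $\pi(T_{q_*})$.}  \label{few}
\end{equation}

Let $\Gamma$ be the monodromy group of $\Sigma\rightarrow Y^{\circ}$. It acts on $\Sigma_{q_*}$ and preserves the set of points of $T_{q_*}$. Put
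\begin{equation*}
R_*=\pi^{-1}(R_1\cap\Sigma^1).
\end{equation*}
We claim that
\begin{equation}
|\gamma R_*\setminus R_*|\leq4\varepsilon g\qquad\text{for all }\gamma\in\Gamma.  \label{almost}
\end{equation}

To see this, put $X=\pi(\gamma R_*\cap\Sigma_*^1)$. By (\ref{single}) and Lemma \ref{many}iv),
\begin{equation*}
|X|\geq3g-3c-3\varepsilon g.
\end{equation*}
Each point of $\Sigma_q\setminus P$ lies on $\operatorname{div}(\omega)$ or on $R_2$, so there are at most $g+5c$ of them. Hence
\begin{equation*}
|X\cap P|\geq2g-8c-3\varepsilon g\geq g.
\end{equation*}
Suppose that $|X\cap P'|\geq\varepsilon g$. By Proposition \ref{detect}ii) and the hypothesis on $\beta$, there are then at least $t$ tuples $\mathbf{x}\in X^{2n}$ with distinct entries which do not lie in $T_q$. For each of them, the tuple $\pi^{-1}(\mathbf{x})$ does not lie in $T_{q_*}$, and so neither does
\begin{equation*}
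\mathbf{y}=\gamma^{-1}\pi^{-1}(\mathbf{x})\in R_*^{2n}.
\end{equation*}
The tuple $\pi(\mathbf{y})$ consists of distinct points of $R_1$, so it lies in $T_q$ by Proposition \ref{detect}i). It does not lie in $\pi(T_{q_*})$, because $\mathbf{y}$ is its only preimage. Since $\mathbf{x}\mapsto\pi(\mathbf{y})$ is injective, this contradicts (\ref{few}). So $|X\cap P'|<\varepsilon g$.

A point of $\gamma R_*\setminus R_*$ either lies outside $\Sigma_*^1$, or is the only preimage of a point of $X\cap P'$ or of a point of $R_2$. So there are at most $2\varepsilon g+\varepsilon g+4c\leq 4\varepsilon g$ such points. This proves (\ref{almost}).

For each orbit $O$ of $\Gamma$ in $\Sigma_{q_*}$ put $p_O=|O\cap R_*|/|O|$. Let $E$ be the union of the orbits with $p_O>1/2$. Writing $\triangle$ for the symmetric difference, we have
\begin{align*}
|E\,\triangle\,R_*|&=\sum\nolimits_O|O|\min\{p_O,1-p_O\}\leq\sum\nolimits_O2|O|\,p_O(1-p_O)\\
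&=\frac1{|\Gamma|}\sum\nolimits_{\gamma\in\Gamma}|\gamma R_*\,\triangle\,R_*|\leq8\varepsilon g.
\end{align*}
The set $E$ is the fiber of a union of connected components of $\Sigma$, so its class $\xi$ lies in $\Xi$. As $q_*$ tends to $q$ along the disk, the divisor $E$ tends to $\pi_*E$. By Lemma \ref{constant}, $\pi_*E$ also has class $\xi$. Finally
\begin{equation*}
R-\pi_*E=R_2+(R_1\setminus\Sigma^1)+\pi_*(R_*-E)
\end{equation*}
is supported on at most $4c+\varepsilon g+8\varepsilon g\leq g/10$ points.
\end{proof}

\begin{theorem}
\label{finite}
Let $c\geq1$, $g\geq(200c)^{50c^2}$ and $|2d-g-2|\leq c$. Let $C$ be a very general point of an irreducible subvariety of codimension at most $c$ in $\mathcal{M}_g$. Then $C$ has only finitely many basepoint-free pencils of degree $d$ whose Petri map is not injective.
\end{theorem}

\begin{proof}
Take for $Z$ a component of the preimage of the subvariety in $\mathcal{M}$. Suppose that $f_1,f_2,\ldots$ are distinct special pencils of degree $d$ on $C$, with line bundles $A_i$. Choose nonzero elements $q_i=\omega_i\cdot df_i$ of $\Lambda$ as in \S\ref{attached}. The curve $C$ is not hyperelliptic, so $K$ separates points. Hence, for a very general choice of $\alpha_1,\alpha_2$ in \S\ref{equations}, the hypothesis of Proposition \ref{near} holds for all the $q_i$.

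Since $\Xi$ is finite, two of the pencils, say $f_i$ and $f_j$, receive the same class $\xi$. Their ramification divisors have classes $K+2A_i$ and $K+2A_j$. So $2A_i-2A_j$ is linearly equivalent to a divisor supported on at most $g/5$ points. This contradicts Proposition \ref{apart}.
\end{proof}

\section{Syzygies of canonical curves}\label{syz}

It remains to pass from pencils to syzygies. As usual, $W^1_d(C)$ denotes the variety of line bundles of degree $d$ with at least two independent sections. We use two known theorems about a smooth curve $C$ of genus $g$ and gonality $k$.

\begin{enumerate}
\item[(a)] (Aprodu \cite[Theorem 2]{A}.) Suppose that $3\leq k\leq g/2+1$ and that
\begin{equation}
\dim W^1_d(C)\leq d-k\qquad\text{for }k\leq d\leq g-k+2.  \label{growth}
\end{equation}
Then $\Cliff(C)=k-2$, and $C$ satisfies Green's conjecture.

\item[(b)] (Hirschowitz--Ramanan \cite{HR} and Voisin \cite{V2}.) The same conclusions hold if $g$ is odd and $k=(g+3)/2$.
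\end{enumerate}

\begin{lemma}
\label{linear}
Let $c$, $g$ and $C$ be as in Theorem \ref{finite}, and suppose that the gonality $k$ of $C$ is at most $g/2+1$. Then $C$ satisfies (\ref{growth}).
\end{lemma}

\begin{proof}
Let $k\leq d\leq g-k+2$. By Lemma \ref{many}i),
\begin{equation*}
|2d-g-2|\leq g-2k+2\leq c,
\end{equation*}
so Theorem \ref{finite} applies in degree $d$. At a map $f$ which is not special, the tangent space $H^0(2A)$ to the space of maps $C\rightarrow\mathbb{P}^1$ has dimension $2d+1-g$. The special pencils are finite in number. So the variety of basepoint-free pencils of degree $d$ has dimension at most
\begin{equation*}
\max\{0,\ 2d-g-2\}\leq d-k.
\end{equation*}
Each line bundle in $W^1_d(C)$ is obtained from a basepoint-free pencil of some degree $d'$, with $k\leq d'\leq d$, by adding $d-d'$ points. Hence
\begin{equation*}
\dim W^1_d(C)\leq\max_{k\leq d'\leq d}\left( (d'-k)+(d-d')\right) =d-k. \qedhere
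\end{equation*}
\end{proof}

\begin{theorem}
\label{green}
Let $c\geq1$ and $g\geq(200c)^{50c^2}$. There is a closed subvariety of codimension greater than $c$ in $\mathcal{M}_g$ outside of which every curve $C$ has $\Cliff(C)=\operatorname{gon}(C)-2$ and satisfies
\begin{equation*}
K_{p,2}(C,K)=0\qquad\text{for all }p<\Cliff(C).
\end{equation*}
\end{theorem}

\begin{proof}
The gonality, the Clifford index and the dimensions of the Koszul groups are constructible functions on $\mathcal{M}_g$. So the curves for which the conclusion fails form a constructible set. If its closure had a component $Z$ of codimension at most $c$, the conclusion would fail at a very general curve $C$ of $Z$. The gonality $k$ of $C$ is at most $(g+3)/2$, and it is at least $3$ by Lemma \ref{many}i). If $k=(g+3)/2$, the conclusion holds for $C$ by (b). Otherwise $k\leq g/2+1$, and it holds by Lemma \ref{linear} and (a). So there is no such component.
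\end{proof}

\begin{thebibliography}{AFPRW}

\bibitem[A]{A} M. Aprodu, \emph{Remarks on syzygies of $d$-gonal curves}, Math. Res. Lett. \textbf{12} (2005), 387--400.

\bibitem[AF]{AF} M. Aprodu and G. Farkas, \emph{Green's conjecture for curves on arbitrary $K3$ surfaces}, Compos. Math. \textbf{147} (2011), 839--851.

\bibitem[AFPRW]{AFPRW} M. Aprodu, G. Farkas, \c{S}. Papadima, C. Raicu and J. Weyman, \emph{Koszul modules and Green's conjecture}, Invent. Math. \textbf{218} (2019), 657--720.

\bibitem[AC]{AC} E. Arbarello and M. Cornalba, \emph{Su una congettura di Petri}, Comment. Math. Helv. \textbf{56} (1981), 1--38.

\bibitem[AC2]{AC2} E. Arbarello and M. Cornalba, \emph{Footnotes to a paper of Beniamino Segre}, Math. Ann. \textbf{256} (1981), 341--362.

\bibitem[CGT]{CGT} C. Ciliberto, G. van der Geer and M. Teixidor i Bigas, \emph{On the number of parameters of curves whose Jacobians possess nontrivial endomorphisms}, J. Algebraic Geom. \textbf{1} (1992), 215--229.

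\bibitem[CFG]{CFG} E. Colombo, P. Frediani and A. Ghigi, \emph{On totally geodesic submanifolds in the Jacobian locus}, Internat. J. Math. \textbf{26} (2015), 1550005.

\bibitem[CPT]{CPT} E. Colombo, G. P. Pirola and A. Tortora, \emph{Hodge-Gaussian maps}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{30} (2001), 125--146.

\bibitem[EV]{EV} H. Esnault and E. Viehweg, \emph{Sur une minoration du degr\'e d'hypersurfaces s'annulant en certains points}, Math. Ann. \textbf{263} (1983), 75--86.

\bibitem[G]{G} M. Green, \emph{Koszul cohomology and the geometry of projective varieties}, with an appendix by M. Green and R. Lazarsfeld, J. Differential Geom. \textbf{19} (1984), 125--171.

\bibitem[HR]{HR} A. Hirschowitz and S. Ramanan, \emph{New evidence for Green's conjecture on syzygies of canonical curves}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{31} (1998), 145--152.

\bibitem[K]{K} M. Kemeny, \emph{Universal secant bundles and syzygies of canonical curves}, Invent. Math. \textbf{223} (2021), 995--1026.

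\bibitem[L]{L} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, Berlin, 2004.

\bibitem[T]{T} M. Teixidor i Bigas, \emph{Green's conjecture for the generic $r$-gonal curve of genus $g\geq3r-7$}, Duke Math. J. \textbf{111} (2002), 195--222.

\bibitem[V1]{V1} C. Voisin, \emph{Green's generic syzygy conjecture for curves of even genus lying on a $K3$ surface}, J. Eur. Math. Soc. \textbf{4} (2002), 363--404.

\bibitem[V2]{V2} C. Voisin, \emph{Green's canonical syzygy conjecture for generic curves of odd genus}, Compos. Math. \textbf{141} (2005), 1163--1190.

\end{thebibliography}

\end{document}
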